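\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=0.95in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}

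\title[Critical dipolar repulsion: smoothness and uniform estimates]{Regularity for the perimeter with critical dipolar repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove sharp partial regularity for sets in $\R^n$ that minimize the perimeter minus a dipolar interaction of critical strength,
\[
\Big(a+\omega_{n-1}\log\frac1\delta\Big)P(E)-\int_E\int_{E^c}\frac{\chi_{\{|x-y|>\delta\}}}{|x-y|^{n+1}}\dd x\dd y .
\]
Both terms diverge as $\delta\to0$. Their difference converges to a renormalized energy, which is also the second term in the expansion of the fractional perimeter at $s=1$. We show that minimizers of this energy are $C^\infty$ for $n\le7$, and $C^\infty$ outside a closed set of dimension at most $n-8$ in general. The underlying $C^{1,\alpha}$ estimate is uniform in the cutoff $\delta$. We also show that the Simons cone is a local minimizer, so the bound $n-8$ is attained.
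\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Problem setup and motivations}
Let $n\ge2$, let $\omega_k$ be the volume of the unit ball of $\R^k$, and write $\omega=\omega_{n-1}$. This paper concerns the regularity of sets $E\subset\R^n$ that minimize
\begin{equation}\label{energy}
\cE_{a,\delta}(E)=\Big(a+\omega\log\frac1\delta\Big)P(E)-\int_E\int_{E^c}J_\delta(x-y)\dd x\dd y,
\qquad J_\delta(z)=\frac{\chi_{\{|z|>\delta\}}}{|z|^{n+1}},
\end{equation}
or its limit $\cE_{a,0}$ as $\delta\to0$. Here $P$ is the perimeter, $a\in\R$ and $\delta\in(0,1]$.

For $n=2$, \eqref{energy} is the sharp interface energy of a layer of parallel dipoles. It models domains in ultrathin ferromagnets, Langmuir monolayers and ferrofluid films, with $\delta$ a microscopic length \cite{KB,MS}. Muratov--Simon \cite{MS} describe it by a dipolar strength $\lambda$, related to our parameter by $a=2(\lambda^{-1}-1)\log\frac1\delta$. For fixed $\lambda<1$ the perimeter dominates, and they obtain curvature estimates that are uniform as $\delta\to0$. At the critical strength $\lambda=1$ the two divergences in \eqref{energy} cancel. There they prove $\Gamma$-convergence to $\cE_{0,0}$ and $L^1$ compactness of generalized minimizers.

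The same limit arises in every dimension from the fractional perimeter $P_s$. Cesaroni--Novaga \cite{CN} proved that
\[
\frac{\omega}{1-s}P-P_s\longrightarrow\cE_{0,0}\qquad\text{as }s\to1^-,
\]
pointwise and in the sense of $\Gamma$-convergence. Kn\"upfer--Shi \cite{KS} treat both approximations in a common framework.

The standard theories do not apply to this energy. For fixed $\delta>0$ the interaction is a volume term, but the resulting estimates hold only at scales of order $\delta\log\frac1\delta$. For $\delta=0$ the energy may be infinite on sets of finite perimeter. Its formal linearization at a hyperplane has symbol $|\xi|^2(\omega\log|\xi|+c)$. This grows faster than $|\xi|^2$, so no maximum principle is available. Goldman--Merlet--Pegon \cite{GMP} proved uniform $C^{1,\alpha}$ estimates in all dimensions for a subcritical problem with rapidly decaying kernels, and they point out that the planar argument of \cite{MS} does not seem to adapt easily to $n>2$. To our knowledge, the following two questions have remained open, even for $n=2$.

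\begin{center}
\begin{minipage}{13cm}
\begin{enumerate}[leftmargin=2.5cm]
\item[{\bf Question 1.}] Are minimizers of $\cE_{a,0}$ smooth, and in which dimensions?\vspace{3mm}
\item[{\bf Question 2.}] For fixed $a$, do minimizers of $\cE_{a,\delta}$ satisfy regularity estimates independent of $\delta$?
\end{enumerate}
\end{minipage}
\end{center}

\subsection{Main results}
We answer both questions. We first write the energy in a form that makes sense locally and for $\delta=0$. For a set $E$ of locally finite perimeter, let $N_E(x,y)$ be the number of points of the reduced boundary $\partial^*E$ on the segment $[x,y]$. A \emph{kernel} is a nonnegative radial Borel function $L$ on $\R^n$. For an open set $\Omega$ we put
\begin{align*}
P_L(E;\Omega)&=\frac12\iint_{\{x,y\}\cap\Omega\ne\emptyset}L(x-y)\,|\chi_E(x)-\chi_E(y)|\dd x\dd y,\\
\cD_L(E;\Omega)&=\iint_{[x,y]\cap\Omega\ne\emptyset}L(x-y)\Big\lfloor\frac{N_E(x,y)}2\Big\rfloor\dd x\dd y .
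\end{align*}
For $\delta\in[0,1]$ we define
\begin{equation}\label{localenergy}
\cE_{a,\delta}(E;\Omega)=aP(E;\Omega)+\cD_{J_\delta\chi_{B_1}}(E;\Omega)-P_{J_1}(E;\Omega).
\end{equation}
By monotone convergence, $\cE_{a,\delta}(E;\Omega)$ increases to $\cE_{a,0}(E;\Omega)$ as $\delta\downarrow0$. If $\delta>0$, $\Omega=\R^n$ and $E$ has finite volume and perimeter, then \eqref{localenergy} equals \eqref{energy}; see Lemma \ref{lem:basic}. We omit $\Omega$ when $\Omega=\R^n$.

\begin{definition}\label{def:main}
\begin{enumerate}[(i)]
\item Let $\Omega$ be bounded and open, and let $\Lambda\ge0$. A set $E$ is a $\Lambda$-minimizer of a functional $\mathcal G$ in $\Omega$ if $\mathcal G(E;\Omega)<\infty$ and
\[
\mathcal G(E;\Omega)\le\mathcal G(F;\Omega)+\Lambda|E\sd F|\qquad\text{whenever }E\sd F\Subset\Omega .
\]
\item $E$ is $\eps$-flat in $B_r(x)$, in the direction of a unit vector $e$, if
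\[
\{y\in B_r(x):(y-x)\cdot e<-\eps r\}\subset E\cap B_r(x)\subset\{y:(y-x)\cdot e\le\eps r\}.
\]
\item $E$ is $\alpha$-regular at $x$ at scale $r$ if, in suitable orthonormal coordinates centered at $x$, it coincides in the cylinder $\{|y'|<r,\ |y_n|<r\}$ with $\{y_n<u(y')\}$, where
\[
u(0)=0,\qquad|\nabla u|\le\tfrac12,\qquad r^\alpha[\nabla u]_{C^{0,\alpha}}\le1 .
\]
\end{enumerate}
\end{definition}

Our first result describes the minimizers of the limit energy.

\begin{theorem}[Smoothness]\label{thm:smooth}
Let $a\in\R$ and let $E$ be a $\Lambda$-minimizer of $\cE_{a,0}$ in $\Omega$. There is a relatively closed set $\Sigma\subset\partial E\cap\Omega$, with
\[
\Sigma=\emptyset\quad\text{if }n\le7,\qquad\dim_{\mathcal H}\Sigma\le n-8\quad\text{if }n\ge8,
\]
such that $(\partial E\cap\Omega)\setminus\Sigma$ is a $C^{1,\alpha}$ hypersurface for every $\alpha\in(0,1)$. The same conclusion holds with $C^\infty$ in place of $C^{1,\alpha}$ in each of the following cases:
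\begin{enumerate}[(a)]
\item $E$ is a $0$-minimizer in $\Omega$ of $F\mapsto\cE_{a,0}(F;\Omega)+\int_{F\cap\Omega}V$, where $V\in C^\infty(\R^n)$;
\item $\Omega=\R^n$, and $E$ minimizes $\cE_{a,0}$ among the sets of finite perimeter with a given volume.
\end{enumerate}
\end{theorem}

The second result is the uniform estimate.

\begin{theorem}[Estimates independent of the cutoff]\label{thm:uniform}
Let $\alpha\in(0,1)$, $a_0\in\R$ and $\Lambda\ge0$. There exist $\eps_0,\rho_0>0$ depending only on $n,\alpha$, and $R_0=R_0(n,\alpha,a_0,\Lambda)>0$, with the following property. Let $a\ge a_0$, $0\le\delta\le R_0$ and $0<R\le R_0$. Let $E$ be a $\Lambda$-minimizer of $\cE_{a,\delta}$ in $B_R(x_0)$, with $x_0\in\partial E$. If $n\le7$, or if $E$ is $\eps_0$-flat in $B_R(x_0)$, then $E$ is $\alpha$-regular at $x_0$ at scale $\rho_0R$.
\end{theorem}

\begin{remark}
(i) For fixed $a$ and volume, volume-constrained minimizers are $\Lambda$-minimizers with $\Lambda$ independent of $\delta$ (Lemma \ref{lem:volume}). Each component of a generalized minimizer in the sense of \cite{MS} is a minimizer for its own volume, so both theorems apply to it.

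(ii) The exact form of the kernel plays no role in Theorem \ref{thm:uniform}. We deduce it from Theorem \ref{thm:eps}, which holds for all measurable radial kernels whose effective surface tension varies slowly with the scale.

(iii) Theorem \ref{thm:eps} does not contain the result of \cite{GMP}, where the tension may drop by a large factor at a single scale. For $n=8$ we prove that $\Sigma$ has dimension zero, but not that it is discrete.
\end{remark}

The restrictions on the dimension cannot be removed.

\begin{theorem}[A singular minimizer]\label{thm:cone}
Let $n\ge8$, $a\in\R$, and
\[
\cC=\{(X,Y,Z)\in\R^4\times\R^4\times\R^{n-8}:|X|<|Y|\}.
\]
There is $R=R(n,a)>0$ such that $\cC$ is a $0$-minimizer of $\cE_{a,\delta}$ in $B_R$ for every $\delta\in[0,R]$. Its singular set $\{X=Y=0\}$ has dimension $n-8$.
\end{theorem}

\subsection{Related works}
The closest results are those of \cite{MS} and \cite{GMP}. The second paper studies $P-\gamma P_\eps$, where $\gamma<1$ is fixed and $P_\eps$ is a nonlocal approximation of the perimeter. Its hypotheses require a power law kernel to decay faster than $|z|^{-2n}$. The energy \eqref{energy} has both the critical value $\gamma=1$ and the slower decay $|z|^{-n-1}$. For the limit energy on a torus, Kn\"upfer--Shi \cite{KS} showed that minimizers of small volume are balls.

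For the classical theory of almost minimal sets we refer to \cite{Giu,Mag,Tam}. When the error in the minimality condition tends to zero with no rate, one obtains Reifenberg flatness \cite{AP,GNR}.

Minimizers of the fractional perimeter itself were studied in \cite{CRS}, and uniformly as $s\to1$ in \cite{CV}. In those works the interaction is attractive and the comparison principle is a main tool. The minimality of the Simons cone for $P_s$ was proved recently in \cite{NP,dPW}. That requires a lower bound for the nonlocal perimeter of a competitor, whereas Theorem \ref{thm:cone} requires an upper bound.

\subsection{Strategy of the proof}
At a scale $r\geq\delta$, the energy behaves like the perimeter with the surface tension
\[
\tau(r)=a+\omega\log\frac1r .
\]
The proof makes this precise in four ways.

\smallskip
\textbf{$\bullet$ Short and long interactions.} Interactions shorter than $r$, together with the part of the perimeter that compensates them, form the nonnegative term $\cD$. This is a rewriting of the representation in \cite{KS}; slicing along lines is also used in \cite{GMP}. Counting crossings shows that cutting and pasting along a sphere changes $\cD$ by a controlled amount. Interactions longer than $r$ have the wrong sign, and we treat them as a tail. After division by $\tau(r)$, both errors carry a factor $1/\log\frac1r$. Tails are normalized in the same way in \cite{BDS} for the fractional logarithmic $p$-Laplacian. It follows that blow-ups minimize the perimeter, and that flatness persists at all smaller scales, as in \cite{AP,GNR}.

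\smallskip
\textbf{$\bullet$ An a priori estimate.} The error $1/\log\frac1r$ is not summable over dyadic scales, so comparison with minimal surfaces does not give a $C^1$ boundary. However, on a $C^{1,\alpha}$ graph the error in the Euler--Lagrange equation is proportional to $[\nabla u]_\alpha/\tau(r)$, and can be absorbed. With a positive cutoff, flat minimizers are known to be $C^{1,\alpha}$. A point selection argument of the kind used in \cite{Sim,Wh} then gives a bound that does not involve the cutoff.

\smallskip
\textbf{$\bullet$ Removing the cutoff.} A penalization of the symmetric difference, in the spirit of \cite{CL}, represents every $\Lambda$-minimizer of the limit energy as a limit of almost minimizers with positive cutoff. The a priori estimate passes to this limit.

\smallskip
\textbf{$\bullet$ Curved segments.} For the cone we use a strict sub-calibration, as in \cite{DP,DM}, and the nonlocal calibration of \cite{Cab,Pag}. The remainder in the calibration identity now has the unfavorable sign. We bound it, with the sharp coefficient of $\log\frac1\delta$, by counting crossings along curves on which the calibrating function is monotone.

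\subsection{Outline}
Section \ref{sec:prelim} contains the basic identities and the classical results that we use. Section \ref{sec:gluing} gives the gluing estimate and compactness. In Section \ref{sec:flat} we propagate flatness and prove the a priori estimate. Theorems \ref{thm:uniform}, \ref{thm:smooth} and \ref{thm:cone} are proved in Sections \ref{sec:uniform}, \ref{sec:smooth} and \ref{sec:cone}, respectively.

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Notation:}
\begin{enumerate}[(i)]
\item $B_r(x)$ and $D_r(x)$ are open balls in $\R^n$ and $\R^{n-1}$, and $Q_r=D_r\times(-r,r)$. We set $c_n=n\omega_n/\omega\ge1$.
\item The sets $E,F,G$ have locally finite perimeter and are identified up to null sets. We write $\partial E$ for the support of $|D\chi_E|$, $\nu_E$ for the outer normal, and $E_{x,r}=(E-x)/r$.
\item For a kernel $L$ we put $m(L)=\frac12\int|z_n|L(z)\dd z$. If $L\in L^1$, we put $H_L[E]=L*(1-2\chi_E)$, which is a continuous function.
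\item $[v]_{\alpha;U}$ is the $C^{0,\alpha}$ seminorm of $v$ on $U$. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $n$, and on $\alpha$ when it is present.
\end{enumerate}

We use the slicing theory of \cite[Section 3.11]{AFP}. Fix $h\in\R^n\setminus\{0\}$. For a.e.\ $x$, the function $t\mapsto\chi_E(x+th)$ is equivalent on $[0,1]$ to a step function. It jumps exactly where $x+th\in\partial^*E$, and it jumps upward exactly where $h\cdot\nu_E<0$. For every Borel function $\varphi\ge0$,
\begin{equation}\label{slicing}
\int_{\R^n}\ \sum_{t\in[0,1]:\,x+th\in\partial^*E}\varphi(x+th,t)\dd x
=\int_{\partial^*E}\int_0^1\varphi(p,t)\,|h\cdot\nu_E(p)|\dd t\dd\Hn(p).
\end{equation}
We write $\mathcal G\simeq\mathcal G'$ if the two functionals, on every bounded open $\Omega$, have the same increments under perturbations compactly contained in $\Omega$.

\begin{lemma}\label{lem:basic}
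Let $L$ be a kernel.
\begin{enumerate}[(i)]
\item Suppose that $L\in L^1$, that $\Omega$ is bounded and that $E\sd F\Subset\Omega$. With $\psi=\chi_F-\chi_E$,
\[
P_L(F;\Omega)-P_L(E;\Omega)=\int\psi\,H_L[E]-\iint L(x-y)\psi(x)\psi(y)\dd x\dd y ,
\]
and the absolute value of this quantity is at most $\|L\|_{L^1}|E\sd F|$.
\item If $L$ is bounded with compact support, then $\cD_L\simeq m(L)P-P_L$. If also $P(E)<\infty$, then $\cD_L(E)=m(L)P(E)-P_L(E)$.
\item If $G$ is a bounded open set with smooth boundary, then $\cD_L(G)\le C_G\int|z|^2L(z)\dd z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identity in (i) follows by expanding $|\chi_F(x)-\chi_F(y)|=(\chi_F(x)-\chi_F(y))^2$. The bound follows from the triangle inequality.

For (ii), the parity of the number of crossings gives
\[
\lfloor N_E(x,y)/2\rfloor=\tfrac12N_E(x,y)-\tfrac12|\chi_E(x)-\chi_E(y)|\qquad\text{for a.e. }(x,y).
\]
If $E\sd F\Subset\Omega$, the crossings outside $\Omega$ cancel in $N_F-N_E$. Now use \eqref{slicing} with $\varphi=\chi_\Omega$, or with $\varphi=1$ for the last assertion. By radial symmetry, $\frac12\int|h\cdot\nu|L(h)\dd h=m(L)$ for every unit vector $\nu$.

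For (iii), we have $|(p'-p)\cdot\nu_G(p)|\le C_G|p'-p|^2$ for $p,p'\in\partial G$. Hence, if $[x,x+h]$ meets $\partial G$ at least twice, every crossing point $p$ satisfies $|h\cdot\nu_G(p)|\le C_G|h|^2$. The claim follows from \eqref{slicing}.
\end{proof}

A \emph{tension} is a nonincreasing, locally Lipschitz function $\tau:(0,1]\to\R$. We associate with it
\[
K_\tau(z)=-\frac{\tau'(|z|)}{\omega|z|^n}\chi_{B_1}(z),\qquad\cF_\tau=\tau(1)P+\cD_{K_\tau}.
\]
Since $\int_{\mathbb S^{n-1}}|z_n|\dd\Hn=2\omega$, we have $m(K_\tau\chi_{B_r^c})=\tau(r)-\tau(1)$. Thus Lemma \ref{lem:basic}(ii) gives
\begin{equation}\label{split}
\cF_\tau\simeq\tau(r)P+\cD_{K_\tau\chi_{B_r}}-P_{K_\tau\chi_{B_r^c}},\qquad0<r\le1 .
\end{equation}
The dipolar energy corresponds to the tension $\tau_{a,\delta}(r)=a-\omega\log\max\{r,\delta\}$. Indeed $\cE_{a,\delta}=\cF_{\tau_{a,\delta}}-P_{J_1}$, and
\begin{equation}\label{cutoffform}
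\cE_{a,\delta}\simeq\Big(a+\omega\log\frac1\delta\Big)P-P_{J_\delta}\qquad\text{for }\delta>0 .
\end{equation}

\begin{definition}\label{def:class}
For $\eta\in(0,\frac12]$, let $\cM(\eta)$ be the family of sets that are $c_n\eta$-minimizers of $\cF_\tau$ in $B_1$ for some tension $\tau$ satisfying
\begin{equation}\label{slow}
\tau(1)=1,\qquad-r\tau'(r)\le\eta\,\tau(r)\quad\text{for a.e. }r\in(0,1).
\end{equation}
\end{definition}

This family increases with $\eta$ and is closed under complements. For $0<\rho\le r\le1$, condition \eqref{slow} implies
\begin{equation}\label{kernelbounds}
1\le\tau(r)\le\tau(\rho)\le\Big(\frac r\rho\Big)^\eta\tau(r),\qquad
K_\tau(z)\le\frac{\eta\,\tau(|z|)}{\omega|z|^{n+1}},\qquad
\int_{B_r^c}K_\tau\le c_n\eta\,\tau(r)\Big(\frac1r-1\Big).
\end{equation}

\begin{lemma}[Scaling]\label{lem:scaling}
Let $r\le1$. Then $E_{x,r}\in\cM(\eta)$ in each of the following cases.
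\begin{enumerate}[(i)]
\item $E$ is a $c_n\eta$-minimizer of $\cF_\tau$ in $B_r(x)$ and \eqref{slow} holds. This is so, in particular, if $E\in\cM(\eta)$ and $B_r(x)\subset B_1$.
\item $E$ is a $\Lambda$-minimizer of $\cE_{a,\delta}$ in $B_r(x)$ and $\eta\,\tau_{a,\delta}(r)\ge\omega+\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (ii) let $\tau=\tau_{a,\delta}$. In both cases $\tau_r=\tau(r\,\cdot)/\tau(r)$ satisfies \eqref{slow}. Use \eqref{split}, bound the long range part by Lemma \ref{lem:basic}(i), rescale, and divide by $r^{n-1}\tau(r)$. This shows that $E_{x,r}$ is a $\Lambda'$-minimizer of $\cF_{\tau_r}$ in $B_1$. In case (i), \eqref{kernelbounds} gives
\[
\Lambda'=\frac r{\tau(r)}\Big(c_n\eta+\int_{B_r^c}K_\tau\Big)\le c_n\eta r+c_n\eta(1-r)=c_n\eta .
\]
In case (ii), $\|J_r\|_{L^1}=n\omega_n/r$ gives $\Lambda'\le(r\Lambda+n\omega_n)/\tau(r)\le c_n\eta$.
\end{proof}

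\begin{lemma}[Volume constraint]\label{lem:volume}
Let $a\in\R$ and $v>0$. There are $\delta_0,r_0,\Lambda>0$, depending only on $n,a,v$, with the following property. If $0\le\delta\le\delta_0$ and $E$ minimizes $\cE_{a,\delta}$ among the sets of finite perimeter and volume $v$, then $E$ is a $\Lambda$-minimizer in every ball of radius $r_0$.
\end{lemma}

\begin{proof}
Here $C$ may depend on $a$ and $v$. Choose $\delta_0\le1$ with $a+\omega\log\frac1{\delta_0}\ge1$, and $r_0$ with $|B_{r_0}|\le v/2$. By monotonicity in $\delta$,
\[
\cE_{a,\delta}(F)\ge\cE_{a,\delta_0}(F)\ge P(F)-n\omega_n|F|/\delta_0 .
\]
Comparison with a ball and Lemma \ref{lem:basic}(iii) give $\cE_{a,\delta}(E)\le C$.

Let $E\sd F\Subset B_{r_0}(x)$. We may assume that $\cE_{a,\delta}(F)\le\cE_{a,\delta}(E)$, and then $P(F)+|\cE_{a,\delta}(F)|\le C$. Define $\lambda$ by $\lambda^n|F|=v$, so that $|\lambda-1|\le C|E\sd F|$. For $\delta>0$ we have $P_{J_\delta}(\lambda F)=\lambda^{n-1}P_{J_{\delta/\lambda}}(F)$. Moreover $P_L(F)\le m(L)P(F)$ for $L=|J_\delta-J_{\delta/\lambda}|$, and $m(L)=\omega|\log\lambda|$. Therefore
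\[
\cE_{a,\delta}(\lambda F)\le\lambda^{n-1}\big(\cE_{a,\delta}(F)+\omega|\log\lambda|P(F)\big).
\]
This inequality passes to the limit $\delta=0$. Hence $\cE_{a,\delta}(E)\le\cE_{a,\delta}(\lambda F)\le\cE_{a,\delta}(F)+C|E\sd F|$.
\end{proof}

We need the following classical results of De Giorgi, Simons, Federer and Tamanini; see \cite{Giu}, \cite[Part III]{Mag} and \cite{Tam}. In (iv), the full range of $\alpha$ comes from the $W^{2,p}$ estimates for graphs of bounded mean curvature.

\begin{proposition}\label{prop:classical}
There is $\eps_1=\eps_1(n)>0$ such that (i)--(iii) hold for every $0$-minimizer $G$ of the perimeter in $B_1$, and (iv) holds.
\begin{enumerate}[(i)]
\item If $x\in\partial G$ and $B_r(x)\subset B_1$, then $|G\cap B_r(x)|\ge cr^n$.
\item If $G$ is $\eps$-flat in $B_1$ in the direction $e_n$ and $\eps\le\eps_1$, then $G$ is in $Q_{1/2}$ the subgraph of a function $u$ with $\|u\|_{C^2}\le C\eps$.
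\item $\partial G\cap B_1$ is smooth outside a relatively closed set. This set is empty if $n\le7$, and has Hausdorff dimension at most $n-8$ otherwise.
\item Let $E$ be a $\Lambda$-minimizer of the perimeter near $x\in\partial E$. If $E$ is $\eps_1$-flat in $B_r(x)$ for all small $r$, then $\partial E$ is near $x$ a $C^{1,\alpha}$ hypersurface for every $\alpha<1$.
\end{enumerate}
\end{proposition}

We close the section with two standard lemmas. The first is due to Simon \cite{Sim}, and holds in $\R^n$ as well as in $\R^{n-1}$.

\begin{lemma}[Absorption]\label{lem:absorb}
Let $j\ge0$ and $\lambda\in(0,\frac12]$. There are $\eps_*,C>0$, depending only on $n,j,\lambda$, with the following property. Let $S$ be a finite, nonnegative, monotone function on the balls contained in $B_R$, subadditive under finite covers. If
\[
S(B_{\lambda r}(y))\le\eps_*S(B_r(y))+\gamma r^{-j}\qquad\text{whenever }B_r(y)\subset B_R,
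\]
then $S(B_{R/2})\le C\gamma R^{-j}$.
\end{lemma}

\begin{proof}
Let $\Theta<\infty$ be the supremum of $r^jS(B_{r/2}(y))$ over all $B_r(y)\subset B_R$. Cover $B_{r/2}(y)$ by $C$ balls $B_{\lambda r/4}(y_i)$ with $y_i\in B_{r/2}(y)$. Since $B_{r/2}(y_i)\subset B_R$, the hypothesis gives $\Theta\le C(2^j\eps_*\Theta+4^j\gamma)$. Choose $\eps_*$ small.
\end{proof}

\begin{lemma}[Campanato estimate]\label{lem:campanato}
Let $\alpha\in(0,1)$ and $w\in C^1(\overline{D_R})$. Suppose that
\[
\Big|\int\nabla w\cdot\nabla\phi\Big|\le\kappa r^\alpha\int|\nabla\phi|\qquad\text{for all }D_r(y)\subset D_R\text{ and }\phi\in C_c^\infty(D_r(y)).
\]
Then $[\nabla w]_{\alpha;D_{R/2}}\le C\kappa+CR^{-\alpha}\|\nabla w\|_{L^\infty(D_R)}$.
\end{lemma}

\begin{proof}
Let $y\in D_{R/2}$ and $r\le R/2$, and let $\bar w$ be the harmonic replacement of $w$ in $D_r(y)$. By density we may take $\phi=w-\bar w$. This gives $\fint_{D_r(y)}|\nabla(w-\bar w)|^2\le\kappa^2r^{2\alpha}$. Let $\Theta(r)$ be the $L^2$ mean oscillation of $\nabla w$ on $D_r(y)$. The interior estimates for $\bar w$ give
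\[
\Theta(\lambda r)\le C\lambda\Theta(r)+C\lambda^{-(n-1)/2}\kappa r^\alpha,\qquad0<\lambda\le\tfrac12 .
\]
Fix $\lambda$ with $C\lambda\le\lambda^\alpha/2$, iterate, and apply Campanato's characterization of $C^{0,\alpha}$.
\end{proof}

\section{Gluing estimate and compactness}\label{sec:gluing}

This section shows that, for small $\eta$, the sets in $\cM(\eta)$ are close to minimizers of the perimeter.

\begin{lemma}[Gluing estimate]\label{lem:gluing}
Let $E\in\cM(\eta)$, and let $G$ be a bounded open set with smooth boundary, possibly empty. Then
\[
\int_{1/2}^{3/4}\big[P(E;B_t)-P(G;B_t)\big]\dd t\le\big|(E\sd G)\cap(B_{3/4}\setminus B_{1/2})\big|+C\eta P(E;B_1)+C_G\eta,
\]
where $C_G$ depends only on $n$ and $G$.
\end{lemma}

\begin{proof}
Let $L=K_\tau\chi_{B_{1/4}}$. By \eqref{kernelbounds}, $\int|z|^2L\le C\eta$. For $t\in(\frac12,\frac34)$ put $F_t=(G\cap B_t)\cup(E\setminus B_t)$.

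On a segment that misses $\partial B_t$, the number $N_{F_t}$ equals $N_E$ or $N_G$. On almost every segment, $N_{F_t}\le N_E+N_G+N_{B_t}$. Hence
\[
\Big\lfloor\frac{N_{F_t}}2\Big\rfloor\le\Big\lfloor\frac{N_E}2\Big\rfloor+\Big\lfloor\frac{N_G}2\Big\rfloor+\Big\lfloor\frac{N_{B_t}}2\Big\rfloor+(N_E+N_G)\chi_{\{[x,y]\cap\partial B_t\ne\emptyset\}} .
\]
A segment $[x,x+h]$ meets $\partial B_t$ only for $t$ in an interval of length at most $|h|$. If $|h|<\frac14$ and this happens for some $t<\frac34$, the segment lies in $B_1$. By \eqref{slicing} and Lemma \ref{lem:basic}(iii), it follows that $\cD_L(F_t;B_1)\le\cD_L(E;B_1)+e(t)$, where $e\ge0$ and
\[
\int_{1/2}^{3/4}e(t)\dd t\le\big(C_G+P(E;B_1)\big)\int|h|^2L(h)\dd h\le C_G\eta+C\eta P(E;B_1).
\]
Now compare $E$ with $F_t$, using \eqref{split} with $r=\frac14$. Since $\tau(\frac14)\ge1$ and $\|K_\tau-L\|_{L^1}\le C\eta$, we get
\[
P(E;B_1)-P(F_t;B_1)\le e(t)+C\eta .
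\]
For a.e.\ $t$ the left-hand side equals $P(E;B_t)-P(G;B_t)-\Hn((E\sd G)\cap\partial B_t)$. Integrate in $t$.
\end{proof}

\begin{proposition}[Compactness and density]\label{prop:compact}
\begin{enumerate}[(i)]
\item If $E_k\in\cM(\eta_k)$ and $\eta_k\to0$, then a subsequence converges in $L^1(B_1)$ to a $0$-minimizer of the perimeter in $B_{1/2}$.
\item There is $\bar\eta=\bar\eta(n)>0$ such that, for $E\in\cM(\bar\eta)$, $x\in\partial E$ and $B_r(x)\subset B_1$,
\[
\min\{|E\cap B_r(x)|,\ |B_r(x)\setminus E|\}\ge cr^n .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1} (perimeter bound). Let $E\in\cM(\eta)$ and $B_r(x)\subset B_1$. Apply Lemma \ref{lem:gluing} to $E_{x,r}$ with $G=\emptyset$. This gives
\[
P(E;B_{r/2}(x))\le C+C\eta P(E;B_r(x)).
\]
For small $\eta$, Lemma \ref{lem:absorb} yields $P(E;B_{1/2})\le C$. Applying this bound to $E_{x,r}$, we obtain $P(E;B_{r/2}(x))\le Cr^{n-1}$.

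\smallskip\noindent
\textbf{Step 2} (proof of (i)). By Step 1, a subsequence converges in $L^1(B_1)$ to a set $E_\infty$. Let $F\sd E_\infty\Subset B_{1/2}$. After rescaling by a factor close to $1$, we may assume that $\sup_kP(E_k;B_1)<\infty$.

Choose bounded smooth sets $G_j\to F\cap B_1$ in $L^1$ with $P(G_j)\to P(F\cap B_1)$. Then $P(G_j;B_t)\to P(F;B_t)$ for a.e.\ $t<1$. Apply Lemma \ref{lem:gluing} to $E_k$ and $G_j$. Let $k\to\infty$, using lower semicontinuity and Fatou's lemma, and then let $j\to\infty$. We find
\[
\int_{1/2}^{3/4}\big[P(E_\infty;B_t)-P(F;B_t)\big]\dd t\le0 .
\]
The integrand is the constant $P(E_\infty;B_{1/2})-P(F;B_{1/2})$, which proves (i).

\smallskip\noindent
\textbf{Step 3} (proof of (ii)). By Proposition \ref{prop:classical}(i), there is $c_0\in(0,\omega_n)$ such that every perimeter minimizer $G$ in $B_{1/2}$ with $|G\cap B_{1/2}|\le c_0$ has $|G\cap B_{1/4}|=0$. By (i) and an argument by contradiction, there is $\bar\eta$ such that
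\[
E\in\cM(\bar\eta),\quad|E\cap B_1|\le c_0\qquad\Longrightarrow\qquad|E\cap B_{1/4}|\le4^{-n}c_0 .
\]
Suppose that $E\in\cM(\bar\eta)$ and $|E\cap B_1|\le2^{-n}c_0$, and let $y\in B_{1/2}$. By Lemma \ref{lem:scaling} we can iterate the implication, starting from $E_{y,1/2}$. This gives $|E\cap B_\rho(y)|\le c_0\rho^n$ for all $\rho=4^{-j}/2$. So $E$ has no point of density one in $B_{1/2}$, and $|E\cap B_{1/2}|=0$. In particular $0\notin\partial E$. Rescaling and passing to the complement prove (ii).
\end{proof}

\begin{remark}\label{rem:transfer}
Let $E_k\in\cM(\bar\eta)$ converge to $E$ in $L^1(B_1)$. By the density estimate, every compact subset of $B_1\setminus\partial E$ has a neighborhood in which $E_k=E$ for large $k$. For points $x_k\to x\in B_1$ this has two consequences.
\begin{enumerate}[(i)]
\item If $x_k\in\partial E_k$, then $x\in\partial E$.
\item If $E$ is $\frac\eps4$-flat in $B_{2r}(x)\subset B_1$, then $E_k$ is $\eps$-flat in $B_r(x_k)$ for large $k$, in the same direction.
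\end{enumerate}
\end{remark}

\section{Persistence of flatness and an a priori estimate}\label{sec:flat}

We first show that flatness at one scale gives flatness at all smaller scales.

\begin{proposition}[Persistence of flatness]\label{prop:persist}
There is $\theta=\theta(n)\in(0,\frac1{32}]$ with the following property. For every $\eps\in(0,\eps_1/2]$ there is $\eta>0$ such that, if $E\in\cM(\eta)$ is $\eps$-flat in $B_1$, then $E$ is $\frac\eps\theta$-flat in $B_r(x)$ for all $x\in\partial E\cap B_{1/8}$ and all $r\le\theta$.
\end{proposition}

\begin{proof}
Let $G$ minimize the perimeter in $B_{1/2}$ and be $2\eps$-flat there. By Proposition \ref{prop:classical}(ii), $G$ is $\frac\eps4$-flat in $B_{2\theta}(x)$ for every $x\in\partial G\cap\overline{B_{1/8}}$, provided that $\theta=\theta(n)$ is small.

We claim that, for small $\eta$, the set $E$ is $\eps$-flat in $B_\theta(x)$ for every $x\in\partial E\cap B_{1/8}$. Otherwise there are counterexamples $E_k$, $x_k$ with $\eta_k\to0$. Along a subsequence, $x_k$ converges and $E_k$ converges to a set $G$ as above. This contradicts Remark \ref{rem:transfer}.

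Applying the claim to $E_{x,\theta^j}$ at the origin, we see by induction that $E$ is $\eps$-flat in $B_{\theta^j}(x)$ for all $j\ge1$. Passing to intermediate radii costs a factor $1/\theta$.
\end{proof}

Next we compute the first variation on a graph. For $x,z,p\in\R^{n-1}$ and $s\in\R$ we write
\[
A(p)=\frac p{\sqrt{1+|p|^2}},\qquad\Gamma_L(z,s)=\int_0^sL(z,s')\dd s',\qquad\Delta_zu(x)=u(x+z)-u(x).
\]

\begin{lemma}[First variation]\label{lem:variation}
Let $E$ be in $Q_\rho$ the subgraph of $u\in C^1(D_\rho)$, with $|u|\le\rho/2$. Let $\phi\in C_c^\infty(D_{\rho/2})$, and let $E_t$ be obtained by replacing $u$ with $u+t\phi$. For a bounded integrable kernel $L$ put $h_L(x)=H_L[E](x,u(x))$. Then
\begin{equation}\label{var1}
\frac{\rm d}{{\rm d}t}\Big|_{t=0}P(E_t;Q_\rho)=\int A(\nabla u)\cdot\nabla\phi,\qquad
\frac{\rm d}{{\rm d}t}\Big|_{t=0}P_L(E_t;Q_\rho)=\int h_L\phi .
\end{equation}
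If $L$ vanishes outside $B_{\rho/4}$, then in $D_{\rho/2}$
\begin{equation}\label{var2}
h_L(x)=-2\int_{\R^{n-1}}\big[\Gamma_L(z,\Delta_zu(x))-\Gamma_L(z,z\cdot\nabla u(x))\big]\dd z ,
\end{equation}
and $m(L)\int A(\nabla u)\cdot\nabla\phi-\int h_L\phi=\int S_L\cdot\nabla\phi$, where
\begin{equation}\label{var3}
S_L(x)=\int_{\R^{n-1}}\int_0^1\big[\Gamma_L(z,z\cdot\nabla u(x))-\Gamma_L(z,\Delta_zu(x-tz))\big]\,z\dd t\dd z .
\end{equation}
\end{lemma}

\begin{proof}
The first formula in \eqref{var1} is classical. The second follows from Lemma \ref{lem:basic}(i), because $H_L[E]$ is continuous and the quadratic term is $O(t^2)$.

Integrating in the vertical variable gives $h_L(x)=-2\int\Gamma_L(z,\Delta_zu(x))\dd z$. The function $z\mapsto\Gamma_L(z,z\cdot p)$ is odd, so \eqref{var2} follows. The substitution $(x,z)\mapsto(x+z,-z)$ changes the sign of $\Gamma_L(z,\Delta_zu(x))$. Therefore
\[
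\int h_L\phi=\iint\Gamma_L(z,\Delta_zu(x))\Delta_z\phi(x)\dd z\dd x
=\iint\!\int_0^1\Gamma_L(z,\Delta_zu(x-tz))\,z\cdot\nabla\phi(x)\dd t\dd z\dd x .
\]
Finally, radial symmetry gives $\frac12\iint L(z,s)|s-z\cdot p|\dd s\dd z=m(L)\sqrt{1+|p|^2}$. Differentiating in $p$, we get $\int\Gamma_L(z,z\cdot p)\,z\dd z=m(L)A(p)$. This proves \eqref{var3}.
\end{proof}

In the rest of this section $\alpha\in(0,1)$ is fixed, and we consider sets satisfying
\begin{equation}\label{apriori}
\partial E\cap B_1\text{ is a }C^1\text{ hypersurface},\qquad[\nu_E]_{\alpha;\partial E\cap B_1}\le128 .
\end{equation}

\begin{lemma}\label{lem:graph}
For every $\sigma\in(0,\frac12]$ there is $\eps_2=\eps_2(\alpha,\sigma)>0$ with the following property. If $E$ satisfies \eqref{apriori} and is $\eps_2$-flat in $B_1$ in the direction $e_n$, then $E$ is in $Q_{1/2}$ the subgraph of a function $u$ with $|u|\le\frac14$, $|\nabla u|\le\sigma$ and $[\nabla u]_{\alpha;D_{1/2}}\le C$. The constant $C$ is independent of $\sigma$.
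\end{lemma}

\begin{proof}
Let $p\in\partial E\cap B_{3/4}$, and suppose that $b=\frac12|\nu_E(p)-e_n|>0$. The unit vector $e=(\nu_E(p)-e_n)/(2b)$ satisfies $e\cdot\nu_E(p)=b$ and $e\cdot e_n=-b$. Let $\ell=(b/256)^{1/\alpha}$. By \eqref{apriori}, $e\cdot\nu_E\ge b/2$ on $\partial E\cap\overline{B_\ell(p)}$. So the segment from $p$ to $p+\ell e$ leaves $E$ at $p$ and cannot return.

Flatness now gives $p_n\le\eps_2$ and $p_n-\ell b\ge-\eps_2$. Thus $b(b/256)^{1/\alpha}\le2\eps_2$. For small $\eps_2$, the normal is therefore as close to $e_n$ as we wish on $\partial E\cap B_{3/4}$. Every vertical segment across $Q_{1/2}\subset B_{3/4}$ starts in $E$, ends outside $E$, and can only exit $E$. Hence it meets $\partial E$ exactly once. The bounds on $u$ follow from the flatness and from the bounds on $\nu_E$.
\end{proof}

\begin{proposition}[A priori estimate]\label{prop:apriori}
There are $\eps_3,\eta_3>0$, depending only on $n$ and $\alpha$, with the following property. Let $E\in\cM(\eta_3)$, with a bounded kernel $K_\tau$. If $E$ satisfies \eqref{apriori} and is $\eps_3$-flat in $B_1$, then
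\[
[\nu_E]_{\alpha;\partial E\cap B_{1/16}}\le1 .
\]
\end{proposition}

\begin{proof}
Let $\sigma\le\frac12$ and $\eta=\eta_3\le\alpha/2$ be small, to be chosen. Put $\eps_3=\eps_2(\alpha,\sigma)$, and let $u$ be given by Lemma \ref{lem:graph}. Fix $D_r(y)\subset D_{1/8}$ and $\phi\in C_c^\infty(D_r(y))$. We split the kernel at the scale of the test function:
\[
L_1=K_\tau\chi_{B_r},\qquad L_2=K_\tau\chi_{B_{1/8}\setminus B_r},\qquad L_3=K_\tau\chi_{B_{1/8}^c}.
\]
Since $K_\tau$ is bounded, \eqref{split} and Lemma \ref{lem:basic}(ii) give
\[
\cF_\tau\simeq\tau(r)P+\big(m(L_1)P-P_{L_1}\big)-P_{L_2}-P_{L_3}.
\]
Compare $E$ with $E_t$ for both signs of $t$. Lemma \ref{lem:variation} yields
\begin{equation}\label{EL}
\Big|\tau(r)\int A(\nabla u)\cdot\nabla\phi+\int S_{L_1}\cdot\nabla\phi-\int(h_{L_2}+h_{L_3})\phi\Big|\le c_n\eta\int|\phi| .
\end{equation}

By \eqref{kernelbounds},
\[
L_1(z,s)\le C\eta\,\tau(r)r^\eta|z|^{-n-1-\eta}\chi_{D_r}(z),\qquad L_2(z,s)\le C\eta\,\tau(r)\max\{|z|,r\}^{-n-1}.
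\]
The right-hand sides are Lipschitz constants for $\Gamma_{L_1}(z,\cdot)$ and $\Gamma_{L_2}(z,\cdot)$. Moreover, for $t\in[0,1]$,
\[
|\Delta_zu(x-tz)-z\cdot\nabla u(x)|\le C|z|^{1+\alpha}.
\]
From \eqref{var3} and \eqref{var2} we obtain, in $D_{1/8}$,
\begin{align*}
|S_{L_1}|&\le C\eta\,\tau(r)r^\eta\int_{D_r}|z|^{1-n+\alpha-\eta}\dd z\le C\eta\,\tau(r)r^\alpha,\\
|h_{L_2}|&\le C\eta\,\tau(r)\int_{\R^{n-1}}\frac{|z|^{1+\alpha}}{\max\{|z|,r\}^{n+1}}\dd z\le C\eta\,\tau(r)r^{\alpha-1}.
\end{align*}
Also $|h_{L_3}|\le\|L_3\|_{L^1}\le C\eta$. Divide \eqref{EL} by $\tau(r)\ge1$ and use $\int|\phi|\le2r\int|\nabla\phi|$. This gives
\[
\Big|\int A(\nabla u)\cdot\nabla\phi\Big|\le C\eta r^\alpha\int|\nabla\phi| .
\]
The map $p\mapsto p-A(p)$ has Lipschitz constant $C\sigma^2$ on $\{|p|\le\sigma\}$. So the oscillation of $\nabla u-A(\nabla u)$ on $D_r(y)$ is at most $C\sigma^2r^\alpha$. Since $\int\nabla\phi=0$, we conclude that
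\[
\Big|\int\nabla u\cdot\nabla\phi\Big|\le C(\eta+\sigma^2)r^\alpha\int|\nabla\phi| .
\]
Lemma \ref{lem:campanato} gives $[\nu_E]_{\alpha;\partial E\cap B_{1/16}}\le[\nabla u]_{\alpha;D_{1/16}}\le C(\eta+\sigma)$. This is at most $1$ if $\eta$ and $\sigma$ are small.
\end{proof}

\section{Uniform regularity}\label{sec:uniform}

The next theorem makes no assumption on the kernel other than \eqref{slow}.

\begin{theorem}[$\eps$-regularity]\label{thm:eps}
Let $\alpha\in(0,1)$. There are $\eps_0,\eta_0,\rho_0>0$, depending only on $n$ and $\alpha$, with the following property. Let $E\in\cM(\eta_0)$ and $0\in\partial E$. If $E$ is $\eps_0$-flat in $B_1$, or if $n\le7$, then $E$ is $\alpha$-regular at $0$ at scale $\rho_0$.
\end{theorem}

\begin{proof}
Fix $\eps>0$ with $2\eps/\theta\le\min\{\eps_1,\eps_2(\alpha,\frac12),\eps_3\}$. Then fix $\eta\le\min\{\bar\eta,\eta_3\}$ for which Proposition \ref{prop:persist} holds with this $\eps$.

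\smallskip\noindent
\textbf{Step 1} (bounded kernels). Let $E\in\cM(\eta)$ have a bounded kernel and be $\eps$-flat in $B_1$ in the direction $e_n$. We do not assume here that $0\in\partial E$. We claim that $E$ is in $Q_{\theta/4}$ the subgraph of a function $u$ with $|\nabla u|\le\frac12$ and $[\nabla u]_\alpha\le C$.

By Lemma \ref{lem:basic}, $\cF_\tau\simeq\tau(0^+)P-P_{K_\tau}$, so $E$ is a $\Lambda'$-minimizer of the perimeter for some finite $\Lambda'$. Propositions \ref{prop:persist} and \ref{prop:classical}(iv) show that $\partial E\cap B_{1/8}$ is a $C^{1,\alpha}$ hypersurface. With $d(x)=\theta-|x|$, the number
\[
M=\sup\Big\{d(x)^\alpha\frac{|\nu_E(x)-\nu_E(y)|}{|x-y|^\alpha}:\ x\ne y\in\partial E\cap B_\theta,\ d(x)\le d(y)\Big\}
\]
is therefore finite.

Suppose that $M>128$. Choose $x,y$ for which the quotient exceeds $M/2$, and set
\[
\ell=d(x)(64/M)^{1/\alpha}\le d(x)/2,\qquad F=E_{x,\ell},\qquad\bar y=(y-x)/\ell .
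\]
Since $d\ge d(x)/2$ on $B_\ell(x)$, we have $[\nu_F]_{\alpha;\partial F\cap B_1}\le2^\alpha\cdot64\le128$. The set $F$ belongs to $\cM(\eta)$ with a bounded kernel, and it is $\frac\eps\theta$-flat in $B_1$. On the other hand,
\[
|\nu_F(0)-\nu_F(\bar y)|>32|\bar y|^\alpha .
\]
This forces $|\bar y|<\frac1{16}$, and contradicts Proposition \ref{prop:apriori}. Hence $M\le128$. It follows that $E_{0,\theta/2}$ satisfies \eqref{apriori}. It is also $\frac{2\eps}\theta$-flat in $B_1$, so Lemma \ref{lem:graph} proves the claim.

\smallskip\noindent
\textbf{Step 2} (general kernels). Let $\eps_0=\eps/8$. Let $E\in\cM(\eta/2)$, with tension $\tau$, be $\eps_0$-flat in $B_1$ in the direction $e_n$. For $\delta\in(0,1)$ put $\tau^\delta(r)=\tau(\max\{r,\delta\})$. This tension satisfies \eqref{slow} and has the bounded kernel $K_\tau\chi_{B_\delta^c}$. The functionals $\cF_{\tau^\delta}$ increase to $\cF_\tau$ as $\delta\downarrow0$.

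Consider the sets $F$ with $F\sd E\subset\overline{B_{1/2}}$. On this class $\cF_{\tau^\delta}(\cdot\,;B_1)$ controls the perimeter. By Lemma \ref{lem:basic}, it differs from $\tau(\delta)P(\cdot\,;B_1)$ by an $L^1$ continuous functional, so it is lower semicontinuous. Hence
\[
F\longmapsto\cF_{\tau^\delta}(F;B_1)+c_n\eta|F\sd E|
\]
has a minimizer $E^\delta$ in the class. By the triangle inequality, $E^\delta$ is a $c_n\eta$-minimizer of $\cF_{\tau^\delta}$ in $B_{1/2}$. Comparison with $E$ gives
\[
\cF_{\tau^{\delta'}}(E^\delta;B_1)+c_n\eta|E^\delta\sd E|\le\cF_\tau(E;B_1)\qquad\text{for }\delta\le\delta' .
\]
In particular, $E^\delta$ converges in $L^1(B_1)$ to a set $E^0$ along some sequence $\delta\to0$. Let $\delta\to0$ and then $\delta'\to0$, and use the minimality of $E$:
\[
\cF_\tau(E^0;B_1)+c_n\eta|E^0\sd E|\le\cF_\tau(E;B_1)\le\cF_\tau(E^0;B_1)+\frac{c_n\eta}2|E^0\sd E| .
\]
All these terms are finite, so $E^0=E$.

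By Lemma \ref{lem:scaling}(i), the sets $(E^\delta)_{0,1/2}$ and $(E^\delta)_{0,1/4}$ belong to $\cM(\eta)$. Since $E$ is $\frac\eps4$-flat in $B_{1/2}$, Remark \ref{rem:transfer} shows that $E^\delta$ is eventually $\eps$-flat in $B_{1/4}$ in the direction $e_n$. By Step 1, $E^\delta$ is a subgraph in $Q_{\theta/16}$, with bounds independent of $\delta$. By the Arzel\`a--Ascoli theorem the same is true of $E$. If $0\in\partial E$, then $E$ is thus $\alpha$-regular at $0$ at some scale $\rho_1(n,\alpha)$, and hence at every smaller scale.

\smallskip\noindent
\textbf{Step 3} (dimensions $n\le7$). We claim that, for some $k=k(n,\alpha)$, every $E\in\cM(1/k)$ with $0\in\partial E$ is $\eps_0$-flat in $B_r$ for some $r\in[1/k,1]$. Otherwise a sequence of counterexamples converges to a perimeter minimizer $G$ in $B_{1/2}$, with $0\in\partial G$. By Proposition \ref{prop:classical}(iii), $G$ is $\frac{\eps_0}4$-flat in some ball $B_{2r}$. This contradicts Remark \ref{rem:transfer}.

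Apply Step 2 to $E_{0,r}$. The theorem follows with $\eta_0=\min\{\eta/2,1/k\}$ and $\rho_0=\rho_1/k$, where we take $k=1$ if $n\ge8$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:uniform}:} Choose $R_0\le1$ with $\eta_0(a_0+\omega\log\frac1{R_0})\ge\omega+\Lambda$. Then $E_{x_0,R}\in\cM(\eta_0)$ by Lemma \ref{lem:scaling}(ii), and Theorem \ref{thm:eps} applies.\qed

\section{Singular set and smoothness}\label{sec:smooth}

In this section $E$ is a $\Lambda$-minimizer of $\cE_{a,0}$ in $\Omega$. Let $\Sigma$ be the set of points of $\partial E\cap\Omega$ near which $\partial E$ is not a $C^1$ hypersurface. It is relatively closed.

\begin{proposition}[Size of the singular set]\label{prop:singular}
The hypersurface $(\partial E\cap\Omega)\setminus\Sigma$ is $C^{1,\alpha}$ for every $\alpha<1$. The set $\Sigma$ is empty if $n\le7$, and $\dim_{\mathcal H}\Sigma\le n-8$ otherwise.
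\end{proposition}

\begin{proof}
The first assertion and the case $n\le7$ follow from Theorem \ref{thm:uniform}. For $n\ge8$ we use Federer's blow-up argument. Suppose that $\mathcal H^d(\Sigma)>0$ for some $d>n-8$. By the density theorem for the Hausdorff content $\mathcal H^d_\infty$ (see \cite[Chapter 11]{Giu}), there are $x\in\Sigma$, $r_k\to0$ and $\kappa>0$ such that
\[
\mathcal H^d_\infty(\Sigma_k)\ge\kappa,\qquad\text{where }\Sigma_k=\Sigma_{x,r_k}\cap\overline{B_{1/4}} .
\]
Since $\tau_{a,0}(r_k)\to\infty$, Lemma \ref{lem:scaling}(ii) gives $E_{x,r_k}\in\cM(\eta_k)$ with $\eta_k\to0$. A subsequence converges to a perimeter minimizer $G$ in $B_{1/2}$. Let $\Sigma_\infty$ be its singular set.

Let $y$ be a limit point of a sequence $y_k\in\Sigma_k$. Then $y\in\partial G$ by Remark \ref{rem:transfer}(i). If $y$ were a regular point of $G$, then Remark \ref{rem:transfer}(ii) and Theorem \ref{thm:eps} would make $y_k$ a regular point of $E_{x,r_k}$ for some $k$. So $y\in\Sigma_\infty$. Consequently every open cover of $\Sigma_\infty$ covers $\Sigma_k$ for large $k$. This gives $\mathcal H^d_\infty(\Sigma_\infty)\ge\kappa$, which contradicts Proposition \ref{prop:classical}(iii).
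\end{proof}

To gain derivatives, we repeat the proof of Proposition \ref{prop:apriori} for difference quotients.

\begin{proposition}[Gain of one derivative]\label{prop:bootstrap}
Assume (a) or (b) of Theorem \ref{thm:smooth}, and let $k\ge1$. If $\partial E$ is of class $C^{k,1/2}$ near a point of $\Omega$, then it is of class $C^{k+1,1/2}$ near that point.
\end{proposition}

\begin{proof}
In case (b) put $V=0$. Choose coordinates in which the point is the origin and the tangent plane is horizontal. For small $\rho\le1$, the set $E$ is in $Q_{4\rho}\subset\Omega$ the subgraph of some $u\in C^{k,1/2}(\overline{D_{4\rho}})$. Put
\[
\sigma=\|\nabla u\|_{L^\infty(D_{4\rho})},\qquad\tau_0=a+\omega\log\frac1\rho .
\]
We take $\rho$ so small that $\sigma\le\frac14$ and $\tau_0\ge1$. Note that $\sigma^2+1/\tau_0\to0$ as $\rho\to0$.

In this proof $C_0$ denotes constants that depend only on $n$. Constants denoted by $C_1$ may also depend on $k$, $\rho$, $V$ and $\|u\|_{C^{k,1/2}}$.

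\smallskip\noindent
\textbf{Step 1} (the equation). Fix a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $[0,\frac12]$ and $\zeta=0$ on $[1,\infty)$. For $0<r\le R\le\rho/4$ define kernels on $\R^n$ by
\[
L_1=\zeta(|\cdot|/r)J_0,\qquad L_2=\big[\zeta(|\cdot|/R)-\zeta(|\cdot|/r)\big]J_0,\qquad L_3=\big[1-\zeta(|\cdot|/R)\big]J_0 .
\]
For $j\ge1$ and $z\in\R^{n-1}$ we have
\begin{equation}\label{symbol}
|\partial_s^j\Gamma_{L_1}(z,s)|\le C(n,j)|z|^{-n-j}\chi_{D_r}(z),\qquad|\partial_s^j\Gamma_{L_2}(z,s)|\le C(n,j)\max\{|z|,r\}^{-n-j}\chi_{D_R}(z).
\end{equation}
For $0<\delta<r/2$ let $L_1^\delta=L_1\chi_{B_\delta^c}$. The number $\tilde\tau=a+\omega\log\frac1\delta-m(L_1^\delta)$ does not depend on $\delta$, and $\tilde\tau\ge\tau_0$. By \eqref{cutoffform},
\[
\cE_{a,\delta}\simeq\tilde\tau P+\big(m(L_1^\delta)P-P_{L_1^\delta}\big)-P_{L_2}-P_{L_3}.
\]
Let $\phi\in C_c^\infty(D_{2\rho})$. Lemma \ref{lem:variation}, applied to $u+t\phi$, computes the derivative of $t\mapsto\cE_{a,\delta}(E_t;Q_{4\rho})$ for small $|t|$. By \eqref{symbol}, the integral \eqref{var3} converges absolutely for $L=L_1$, and $|S_{L_1^\delta}-S_{L_1}|=O(\delta^{1/2})$ uniformly in $x$ and $t$. The derivatives therefore converge uniformly as $\delta\to0$, and $t\mapsto\cE_{a,0}(E_t;Q_{4\rho})$ is differentiable. Minimality gives
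\begin{equation}\label{ELlimit}
\tilde\tau\int A(\nabla u)\cdot\nabla\phi+\int S_{L_1}\cdot\nabla\phi=\int\big(h_{L_2}+h_{L_3}-V(x,u(x))\big)\phi .
\end{equation}
In case (b) this holds for all $\phi$ with $\int\phi=0$, since such variations preserve the volume.

\smallskip\noindent
\textbf{Step 2} (a chain rule). Fix a unit vector $e\in\R^{n-1}$, a multi-index $\beta$ with $|\beta|=k-1$, and $0<\mu<\rho$. Put
\[
d_\mu v=\frac{v(\cdot+\mu e)-v}\mu,\qquad\cT=\partial^\beta d_\mu,\qquad w=\cT u .
\]
Then $w\in C^{1,1/2}(\overline{D_\rho})$ and $|w|\le C_1$. No constant below depends on $\mu$.

Let $\Phi$ be smooth, with bounded derivatives of orders $1,\dots,k+1$. Let $v_1,v_2$ range in a bounded subset of $C^{k-1}(D_{2\rho})$, with $|v_1|\le\sigma$. We claim that, pointwise in $D_\rho$,
\begin{equation}\label{chain}
\big|\cT[\Phi(v_1)-\Phi(v_2)]\big|\le\sup_{|p|\le\sigma}|D\Phi(p)|\,|\cT(v_1-v_2)|+C'\big(1+|\cT v_2|\big)\|v_1-v_2\|_{C^{k-1}(D_{2\rho})},
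\end{equation}
where $C'$ depends only on $n$, $k$ and the stated bounds. Indeed, let $W[v]=\int_0^1D\Phi\big((1-s)v+sv(\cdot+\mu e)\big)\dd s$. Leibniz's rule gives
\[
\cT[\Phi(v)]=W[v]\,\cT v+\sum_{0\ne\gamma\le\beta}\binom\beta\gamma\partial^\gamma W[v]\;d_\mu\partial^{\beta-\gamma}v .
\]
In the sum, $|d_\mu\partial^{\beta-\gamma}v|\le\|v\|_{C^{k-1}}$. So both the sum and $W[v]$ are Lipschitz maps from bounded subsets of $C^{k-1}(D_{2\rho})$ to $L^\infty(D_\rho)$, uniformly in $\mu$. This proves \eqref{chain}.

\smallskip\noindent
\textbf{Step 3} (estimate of each term). Let $D_{4R}(y)\subset D_\rho$, and put
\[
M_1=[\nabla w]_{1/2;D_{2R}(y)},\qquad M_0=1+\|\nabla w\|_{L^\infty(D_{2R}(y))}.
\]
For $0<|z|<R$ and $t\in[0,1]$ take
\[
v_1=\frac z{|z|}\cdot\nabla u,\qquad v_2=\frac{\Delta_zu(\cdot-tz)}{|z|}=\int_0^1\frac z{|z|}\cdot\nabla u\big(\cdot+(s-t)z\big)\dd s .
\]
Then $\|v_1-v_2\|_{C^{k-1}(D_{2\rho})}\le C_1|z|^{1/2}$. In $D_R(y)$ we also have $|\cT(v_1-v_2)|\le M_1|z|^{1/2}$ and $1+|\cT v_2|\le M_0$. By \eqref{symbol}, the functions
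\[
\Phi(p)=|z|^n\,\Gamma_{L_1}(z,|z|p)\qquad\text{and}\qquad\Phi(p)=\frac{\max\{|z|,r\}^{n+1}}{|z|}\,\Gamma_{L_2}(z,|z|p)
\]
satisfy $|\Phi^{(j)}|\le C(n,j)$ for all $j\ge1$. For both of them, \eqref{chain} gives
\[
\big|\cT[\Phi(v_1)-\Phi(v_2)]\big|\le(C_0M_1+C_1M_0)|z|^{1/2}\qquad\text{in }D_R(y).
\]
Since also $\|\Phi(v_1)-\Phi(v_2)\|_{C^{k-1}}\le C_1|z|^{1/2}$, we may apply $\cT$ under the integrals \eqref{var2} and \eqref{var3}. Integration in $z$ yields
\[
|\cT S_{L_1}|+r|\cT h_{L_2}|\le(C_0M_1+C_1M_0)\,r^{1/2}\qquad\text{in }D_R(y).
\]

Next apply \eqref{chain} with $\Phi(p)=p-A(p)$, $v_1=\nabla u$ and $v_2=\nabla u(\cdot+z)$, at points $x$ such that $x,x+z\in D_R(y)$. This gives
\[
\big[\nabla w-\cT[A(\nabla u)]\big]_{1/2;D_R(y)}\le C_0\sigma^2M_1+C_1M_0 .
\]
Finally, $\|D^jH_{L_3}[E]\|_{L^\infty}\le\|D^jL_3\|_{L^1}\le C(n,j)R^{-1-j}$. Since $u\in C^k$, it follows that
\[
\big|\cT[h_{L_3}-V(\cdot,u)]\big|\le C_1R^{-k-1}.
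\]

\smallskip\noindent
\textbf{Step 4} (absorption). Let $D_r(y')\subset D_R(y)$ and $\phi\in C_c^\infty(D_r(y'))$. Let $\cT^*$ be the adjoint of $\cT$. The function $\cT^*\phi$ is supported in $D_{2\rho}$ and has mean zero, so it is admissible in \eqref{ELlimit}. Divide by $\tilde\tau\ge\tau_0$ and use Step 3:
\[
\Big|\int\nabla w\cdot\nabla\phi\Big|\le\Big[C_0\Big(\sigma^2+\frac1{\tau_0}\Big)M_1+C_1M_0+C_1R^{-k-1}\Big]r^{1/2}\int|\nabla\phi| .
\]
By Lemma \ref{lem:campanato},
\[
[\nabla w]_{1/2;D_{R/2}(y)}\le C_0\Big(\sigma^2+\frac1{\tau_0}\Big)M_1+C_1R^{-1/2}M_0+C_1R^{-k-1}.
\]
Let $\eps_*$ be given by Lemma \ref{lem:absorb} for $j=k+1$ and $\lambda=\frac18$. Fix $\rho$ so small that $C_0(\sigma^2+1/\tau_0)\le\eps_*/2$. For $0<\ell\le R$, Taylor's formula gives
\[
M_0\le1+\ell^{1/2}[\nabla w]_{1/2;D_{4R}(y)}+2\ell^{-1}\|w\|_{L^\infty(D_\rho)} .
\]
Taking for $\ell$ a small fixed multiple of $R$, we arrive at
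\[
[\nabla w]_{1/2;D_{R/2}(y)}\le\eps_*[\nabla w]_{1/2;D_{4R}(y)}+C_1R^{-k-1}\qquad\text{whenever }D_{4R}(y)\subset D_\rho .
\]
The H\"older seminorm on a ball is subadditive under finite covers by balls, and here it is finite for each $\mu>0$. Lemma \ref{lem:absorb} gives $[\nabla w]_{1/2;D_{\rho/2}}\le C_1$. Together with $|w|\le C_1$, this bounds $w$ in $C^{1,1/2}(D_{\rho/2})$ uniformly in $\mu$. Letting $\mu\to0$ for all $e$ and $\beta$, we obtain $u\in C^{k+1,1/2}(D_{\rho/2})$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:smooth}:} The first part is Proposition \ref{prop:singular}. In case (a), $E$ is a $\Lambda$-minimizer with $\Lambda=\sup_\Omega|V|$. In case (b), it is a $\Lambda$-minimizer in all small balls by Lemma \ref{lem:volume}. So Proposition \ref{prop:singular} applies in both cases, and Proposition \ref{prop:bootstrap} gives smoothness by induction on $k$.\qed

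\section{A singular minimizer}\label{sec:cone}

In this section $n\ge8$. For $x=(X,Y,Z)\in\R^4\times\R^4\times\R^{n-8}$ let
\[
\varrho=\sqrt{|X|^2+|Y|^2},\qquad q=\frac{|X|^2-|Y|^2}{\varrho^2},\qquad f=\varrho^{7/2}q,\qquad g=\frac{\nabla f}{|\nabla f|}.
\]
Then $\cC=\{f<0\}$. On $\{\varrho>0\}$ we have
\[
\nabla\varrho\cdot\nabla q=0,\qquad\Delta\varrho=\frac7\varrho,\qquad|\nabla q|^2=\frac{4(1-q^2)}{\varrho^2},\qquad\Delta q=-\frac{16q}{\varrho^2}.
\]
Hence $g=(\frac72q\nabla\varrho+\varrho\nabla q)/W$ with $W^2=4+\frac{33}4q^2$, and
\[
\dv g=\frac q{\varrho W^3}\Big(\frac{17}2W^2-33(1-q^2)\Big)=\frac q\varrho\cdot\frac{1+\frac{825}8q^2}{W^3}.
\]
Thus $\dv g$ has the sign of $f$, and $|\dv g|$ is comparable to $|q|/\varrho$.

Fix a set $F$ with $F\sd\cC\Subset B_1$. The field $g$ is bounded, it is smooth away from a subspace of codimension $8$, and $g=\nu_\cC$ on $\partial^*\cC$. The divergence theorem therefore gives
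\begin{equation}\label{deficit}
P(F;B_1)-P(\cC;B_1)=\Pi_1+\Pi_2,\qquad\Pi_1=\int_{\partial^*F}(1-g\cdot\nu_F)\dd\Hn,\quad\Pi_2=\int_{F\sd\cC}|\dv g| .
\end{equation}
We shall bound the increment of $P_{J_\delta}$ by the same two nonnegative quantities. We begin with an estimate for the far field.

\begin{lemma}\label{lem:far}
Let $b\in(0,1]$ and $\varrho(p)>0$. Then
\[
\int_{\{|f(y)|\le|f(p)|,\ |y-p|\ge b\varrho(p)\}}\frac{\dd y}{|y-p|^{n+1}}\le C(n,b)\frac{|q(p)|}{\varrho(p)}.
\]
\end{lemma}

\begin{proof}
By scaling we may assume that $\varrho(p)=1$, so that $t=|f(p)|=|q(p)|$. The subset of $\mathbb S^7$ where $|q|\le s$ has measure at most $Cs$. Hence, for $R\ge1$,
\[
|\{|f|\le t\}\cap B_R(p)|\le CR^{n-8}\int_0^{2R}t\rho^{-7/2}\rho^7\dd\rho\le CtR^{n-7/2}.
\]
Sum over $B_1(p)\setminus B_b(p)$ and the dyadic annuli outside $B_1(p)$.
\end{proof}

The next lemma compares the nonlocal and the classical mean curvature of the level sets of $f$.

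\begin{lemma}\label{lem:leaves}
For $\delta>0$ let $\mathsf H_\delta(x)=\int J_\delta(x-y)\sign(f(y)-f(x))\dd y$. Then
\[
\Big|\mathsf H_\delta(x)-\omega\log_+\!\Big(\frac{\varrho(x)}\delta\Big)\dv g(x)\Big|\le C\frac{|q(x)|}{\varrho(x)} .
\]
\end{lemma}

\begin{proof}
By scaling and symmetry we may assume that $x=x_\vartheta=(\cos\vartheta\,e_1,\sin\vartheta\,e_1,0)$ with $\vartheta\in[0,\frac\pi2]$. Then $q=q(x)=\cos2\vartheta$ and $|\vartheta-\frac\pi4|\le|q|$. The reflection that exchanges $X$ and $Y$ fixes $x_{\pi/4}$ and changes the sign of $f$. Hence
\begin{equation}\label{odd}
(L*\sign f)(x_{\pi/4})=0\qquad\text{for every integrable kernel }L .
\end{equation}
Choose orthonormal coordinates centered at $x_\vartheta$, depending smoothly on $\vartheta$, with last axis $g(x_\vartheta)$. For a small $b=b(n)$, the set $\{f<f(x_\vartheta)\}$ is in $Q_b$ the subgraph of a function $v_\vartheta(z)$. This function is smooth in $(\vartheta,z)$, and
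\[
|v_\vartheta(z)|\le C|z|^2\le|z|,\qquad\Delta v_\vartheta(0)=-\dv g(x_\vartheta).
\]
Split $J_\delta=L+L'$, with $L=J_\delta\chi_{B_b}$ and $L'=J_{\max\{\delta,b\}}$.

By Lemma \ref{lem:far}, the contribution of $L'$ to $\mathsf H_\delta(x)$ differs from $(L'*\sign f)(x)$ by at most $C|q|$. The total variation of $L'$ is bounded independently of $\delta$, so $L'*\sign f$ has Lipschitz constant at most $C$. By \eqref{odd}, the contribution of $L'$ is $O(|q|)$. This completes the proof if $\delta\ge b$.

Let $\delta<b$. By \eqref{odd}, the contribution of $L$ is
\[
-2\int_{D_b}\Gamma_L(z,v_\vartheta(z))\dd z=-2\int_{D_b}\int_{v_{\pi/4}(z)}^{v_\vartheta(z)}L(z,s)\dd s\dd z .
\]
The function $w=v_\vartheta-v_{\pi/4}$ satisfies
\[
|w(z)|\le C|q||z|^2,\qquad\big|w(z)-\tfrac12D^2w(0)z\cdot z\big|\le C|q||z|^3 .
\]
In the range of integration $|s|\le C|z|^2\le|z|$. So $|L(z,s)-L(z,0)|\le C|z|^{1-n}$, except when $|z|\in[\frac\delta2,\delta]\cup[\frac b2,b]$, where the bound is $|z|^{-n-1}$. Up to an error $O(|q|)$, the contribution of $L$ is therefore
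\[
-\int_{D_b\setminus D_\delta}\frac{D^2w(0)z\cdot z}{|z|^{n+1}}\dd z=-\omega\log\frac b\delta\,\Delta w(0)=\omega\log\frac b\delta\,\dv g(x).
\]
Since $|\dv g(x)|\le C|q|$, the lemma follows.
\end{proof}

It remains to estimate the pairs of points that $F$ orders differently from $f$. Let
\[
\cI=\{(x,y):f(x)<f(y),\ x\notin F,\ y\in F\}.
\]

\begin{lemma}\label{lem:inversions}
For $0<\delta\le1$,
\[
2\iint_\cI J_\delta(x-y)\dd x\dd y\le\Big(\omega\log\frac1\delta+C\Big)\Pi_1+C\Pi_2 .
\]
\end{lemma}

\begin{proof}
Let $b=b(n)\le\frac1{100}$ be a small constant, to be fixed in Step 2.

\smallskip\noindent
\textbf{Step 1} (distant pairs). Let $(x,y)\in\cI$ with $|x-y|\ge b\varrho(x)$. Since $\varrho$ is $1$-Lipschitz, also $|x-y|\ge\frac b2\varrho(y)$. If $|f(y)|\ge|f(x)|$, then $f(y)>0$ and $y\in F\setminus\cC$. Otherwise $f(x)<0$ and $x\in\cC\setminus F$. In both cases a point of the pair where $|f|$ is largest lies in $F\sd\cC$. By Lemma \ref{lem:far}, these pairs contribute at most $C\int_{F\sd\cC}|q|/\varrho\le C\Pi_2$.

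\smallskip\noindent
\textbf{Step 2} (charts). By a Whitney construction there are points $p_i$, with $r_i=\varrho(p_i)$, and a partition of unity $\{\zeta_i\}$ on $\{\varrho>0\}$ with the following properties. The function $\zeta_i$ is supported in $B_{br_i}(p_i)$, it satisfies $|\nabla\zeta_i|\le C/r_i$, and the balls $U_i=B_{20br_i}(p_i)$ have bounded overlap. Fix $i$, and define on $U_i$
\[
\Psi(x)=x+\Big(\frac{f(x)-f(p_i)}{|\nabla f(p_i)|}-g(p_i)\cdot(x-p_i)\Big)g(p_i).
\]
Then $\Psi(p_i)=p_i$, $D\Psi(p_i)={\rm Id}$ and $|D^2\Psi|\le C/r_i$. We fix $b$ so that $|D\Psi-{\rm Id}|\le\frac1{10}$ on $U_i$. Then $\Psi$ is a diffeomorphism onto a set containing $B_{18br_i}(p_i)$. In this chart $f$ is affine:
\begin{equation}\label{affine}
f(x)-f(p_i)=|\nabla f(p_i)|\;g(p_i)\cdot(\Psi(x)-p_i).
\end{equation}

\smallskip\noindent
\textbf{Step 3} (close pairs). Put $\xi=\Psi(x)$ and $\xi+k=\Psi(y)$. Define
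\[
w(\xi,k)=\frac{\zeta_i(x)J_\delta(x-y)}{\det D\Psi(x)\det D\Psi(y)}\qquad\text{if }|x-y|<b\varrho(x)\text{ and }k\cdot g(p_i)>0,
\]
and $w=0$ otherwise. Where $w\ne0$ we have $x,y\in B_{3br_i}(p_i)$, so the segment $[\xi,\xi+k]$ lies in $B_{4br_i}(p_i)$. If moreover $(x,y)\in\cI$, this segment starts outside $\tilde F=\Psi(F\cap U_i)$ and ends inside it. Apart from a null set of pairs, it therefore crosses $\partial^*\tilde F$ at a point where $k\cdot\nu_{\tilde F}<0$. By \eqref{affine} and \eqref{slicing},
\[
I_i:=\iint_{\cI\cap\{|x-y|<b\varrho(x)\}}\zeta_i(x)J_\delta(x-y)\dd x\dd y
\le\int_{\partial^*\tilde F}\int_0^1\!\int_{\R^n}w(\tilde p-tk,k)\,(k\cdot\nu_{\tilde F}(\tilde p))_-\dd k\dd t\dd\Hn(\tilde p).
\]
Substitute $\tilde p=\Psi(p)$ and $k=D\Psi(p)h$. By the transformation rule for reduced boundaries \cite[Proposition 17.1]{Mag},
\[
(k\cdot\nu_{\tilde F}(\tilde p))_-\dd k\dd\Hn(\tilde p)=(\det D\Psi(p))^2\,(h\cdot\nu_F(p))_-\dd h\dd\Hn(p).
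\]
Suppose that $w(\tilde p-tk,k)\ne0$, and let $x,y$ be the corresponding points. The bounds on $\Psi$ give
\[
\tfrac12|x-y|\le|h|\le2|x-y|\le\varrho(p),\qquad|x-p|+|y-p|\le C|h|,\qquad|y-x-h|\le C\frac{|h|^2}{\varrho(p)} .
\]
In particular $|h|>\delta/2$. Differentiating \eqref{affine} shows that $h\cdot g(p)>0$. Moreover
\[
w(\tilde p-tk,k)\,(\det D\Psi(p))^2\le\Big(\zeta_i(p)+C\frac{|h|}{\varrho(p)}\Big)|h|^{-n-1}.
\]
Summing over $i$ and using the bounded overlap, we obtain
\[
\sum_iI_i\le\int_{\partial^*F}\int_{\{\delta/2<|h|\le\varrho(p),\ h\cdot g(p)>0\}}\Big(1+C\frac{|h|}{\varrho(p)}\Big)\frac{(h\cdot\nu_F(p))_-}{|h|^{n+1}}\dd h\dd\Hn(p).
\]
For unit vectors $g$ and $\nu$, the integrals of $|e\cdot\nu|$ and of $e$ over the hemisphere $\{e\in\mathbb S^{n-1}:e\cdot g>0\}$ are $\omega$ and $\omega g$. Hence the integral of $(e\cdot\nu)_-$ over this hemisphere is $\frac\omega2(1-g\cdot\nu)$. It follows that
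\[
2\sum_iI_i\le\int_{\partial^*F}\Big(\omega\log_+\frac{2\varrho}\delta+C\Big)(1-g\cdot\nu_F)\dd\Hn .
\]
The integrand vanishes outside $B_1$, and $\varrho\le1$ in $B_1$. Together with Step 1, this proves the lemma.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:cone}:} We first check that the cone has finite energy. Its boundary is the zero set of the quadratic form $\mathsf q=|X|^2-|Y|^2$, and $|\nabla\mathsf q|=2\varrho$. If $p$ and $p+th$ lie on $\partial\cC$ and $0<|t|\le1$, then $|\nabla\mathsf q(p)\cdot h|=|t\,\mathsf q(h)|\le|h|^2$. By \eqref{slicing},
\[
\cD_{J_0\chi_{B_1}}(\cC;B_1)\le\int_{\partial\cC\cap B_2}\frac{\dd\Hn}{\varrho}\int_{B_1}|h|^{1-n}\dd h<\infty .
\]

Now let $F\sd\cC\Subset B_1$ and $0<\delta\le1$. For a.e.\ $(x,y)$,
\[
|\chi_F(x)-\chi_F(y)|=\sign(f(y)-f(x))\big(\chi_F(x)-\chi_F(y)\big)+2\chi_\cI(x,y)+2\chi_\cI(y,x).
\]
The same identity holds for $\cC$ without the last two terms. Subtract the two identities, multiply by $\frac12J_\delta(x-y)$, and integrate:
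\[
P_{J_\delta}(F;B_1)-P_{J_\delta}(\cC;B_1)=\int(\chi_F-\chi_\cC)\mathsf H_\delta+2\iint_\cI J_\delta(x-y)\dd x\dd y .
\]
By Lemma \ref{lem:leaves}, the first term on the right is at most $(\omega\log\frac1\delta+C)\Pi_2$. By Lemma \ref{lem:inversions} and \eqref{deficit}, there is $C_*=C_*(n)$ such that
\[
P_{J_\delta}(F;B_1)-P_{J_\delta}(\cC;B_1)\le\Big(\omega\log\frac1\delta+C_*\Big)\big(P(F;B_1)-P(\cC;B_1)\big).
\]
If instead $F\sd\cC\Subset B_R$ and $0<\delta\le R\le1$, scaling gives the same inequality in $B_R$, with $\log\frac R\delta$ in place of $\log\frac1\delta$. By \eqref{cutoffform},
\[
\cE_{a,\delta}(F;B_R)-\cE_{a,\delta}(\cC;B_R)\ge\Big(a+\omega\log\frac1R-C_*\Big)\big(P(F;B_R)-P(\cC;B_R)\big).
\]
Choose $R$ so that the first factor on the right is positive. The second factor is nonnegative by \eqref{deficit}. This proves the theorem for $\delta\in(0,R]$, and the case $\delta=0$ follows by monotone convergence.\qed

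\end{document}
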